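# Regular differential equations over polynomially bounded structures

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification: Primary 03C64; Secondary 03C10*

**Abstract.** Let $\mathcal R$ be a polynomially bounded o-minimal expansion of the real field. We show that $\mathcal R$ remains polynomially bounded, with the same exponents, when the restrictions of $\exp$ and $\sin$ to a compact interval are added. The same holds for compact pieces of solutions of arbitrary nonsingular differential equations with smooth definable coefficients. We also describe all sets definable in the expanded structure.

## 1. Introduction

This paper applies two facts about valuations, also used in [Tr], to a question about the growth of definable functions. We begin with the terminology.

Throughout, $\mathcal R$ is a polynomially bounded o-minimal expansion of the real field. Its **field of exponents** $\Lambda$ consists of the real numbers $\lambda$ for which $x^\lambda$ is definable. Unless another structure is named, "definable" means definable in $\mathcal R$ with parameters. For o-minimality we refer to [vdD1].

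Several basic theorems about such structures assume that $\mathcal R$ defines the restriction of $\exp$, or of certain power functions, to a compact interval. Examples are the quantifier elimination for $(\mathcal R,\exp)$ in [vdD-S] and Miller's theorem on adjoining power functions [Mi2]. Later work such as [Ka] inherits the assumption. One would like to arrange it by adding the missing function, and this leads to the following question.

> Is $(\mathcal R,\exp|_{[0,1]})$ polynomially bounded? If so, is its field of exponents still $\Lambda$?

We know this question, also with the restricted sine, from the work of Miller (see [Mi1], [Mi2]), and we are not aware of an earlier solution. We answer both parts affirmatively, for a much larger class of functions.

**(1.1) Definition.** Let $W\subseteq\mathbb R^p\times\mathbb R^q$ be open and let $P:W\to\mathbb R^{q\times p}$ be definable and $C^\infty$. Suppose that the system
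$$dw=P(y,w)\,dy$$
is completely integrable, which is automatic for $p=1$. A **restricted solution** is the restriction $\varphi:Q\to\mathbb R^q$ to a nonempty compact box $Q$ of a solution defined on a neighbourhood of $Q$.

The product $(y_1,y_2)\mapsto(\varphi_1(y_1),\varphi_2(y_2))$ of two restricted solutions is again one. Let $\Phi$ be a set of restricted solutions and let $\mathcal R_\Phi$ be the expansion of $\mathcal R$ by their graphs. We may and do assume that $\Phi$ is closed under finite products, including the empty one. Our main result is Theorem (6.4), which says:

(a) $\mathcal R_\Phi$ is o-minimal and polynomially bounded, with field of exponents $\Lambda$.

(b) Every set definable in $\mathcal R_\Phi$ is existentially definable from $\Phi$ and the definable sets of $\mathcal R$.

(c) Every germ at $+\infty$ definable in $\mathcal R_\Phi$ is approximated to any order by germs definable in $\mathcal R$.

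For Pfaffian equations, o-minimality of $\mathcal R_\Phi$ is due to Speissegger [Sp], and [LMS] bounds the definable functions by iterates of $\exp$. For equations that are not Pfaffian, even o-minimality appears to be new. When $\mathcal R$ is the real field, (b) goes back to Wilkie [Wi] and Gabrielov [Ga]. A complement theorem for nested Pfaffian sets over structures with analytic cell decomposition is proved in [LS]. Statement (a) is clear when $\mathcal R$ and $\Phi$ both lie in one of the known quasianalytic structures, such as those of [RSW]. A general $\mathcal R$, however, need not have $C^\infty$ cell decomposition [LG-R], and it can be incompatible with restricted analytic functions [LG].

To explain the method we recall a notion from [Tr].

**(1.2) Definition.** The **invariance group** of a cut $p$ of an ordered field is $G(p)=\{a\mid a+p=p\}$, and its **invariance ring** is $\{a\mid aG(p)\subseteq G(p)\}$. A nondefinable cut with $G(p)=0$ is called **dense**.

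The analysis in [Tr] rests on two facts. First, all convex valuation rings are $T$-convex, so a cut can be examined in the residue field of its invariance ring ([Tr], (4.7)). Second, by the valuation property, one new element adds at most one dimension to the value group ([Tr], (4.1), (4.2)).

We use the same two facts. Suppose $y$ is infinitesimally close to a point $y^*$ at which $\varphi$ is already known. By Taylor's formula, the invariance group of the cut of $\varphi(y)$ lies below all powers of $|y-y^*|$. In the residue field that kills these small elements, $\varphi(y)$ is an old element or realizes a dense cut, and so it creates no new value.

What this argument lacks is a supply of suitable points $y^*$; see Example (7.3). They are provided by Theorem (4.1), which is the main new step. It lifts a solution from a residue field to a true solution satisfying the same definable relations.

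Three further devices are borrowed. We count with differentials as in [Ax]. We pass from a valuation inequality to model completeness, and find nonsingular points by Lagrange multipliers, as in [Wi]. The final induction on complements is the usual one from subanalytic geometry.

## 2. Convex valuation rings and differentials

Let $\mathscr L$ be a language for $\mathcal R$ with a symbol for every definable set and function, including a constant for each real number. Let $T$ be the $\mathscr L$-theory of $\mathcal R$.

Let $M$ be a $\kappa$-saturated elementary extension of $\mathbb R$ with *all* relations named, where $\kappa>2^{2^{\aleph_0}}$. Every real function extends to $M$, and the theorems of calculus hold in $M$ for families of such functions. We use this transfer without comment.

A **submodel** is an $\mathscr L$-substructure of $M$. It contains $\mathbb R$ and is an elementary $\mathscr L$-substructure. We write $k\langle A\rangle$ for the submodel generated by $k\cup A$, and $\langle A\rangle$ for $\mathbb R\langle A\rangle$. Bases, the rank $\operatorname{rk}$, and "definable over $k$" refer to $\mathscr L$.

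Let $u$ be a finite basis of $K$ over $k$. A property of $u$ that is definable over $k$ holds on an open cell around $u$, and functions definable over $k$ are $C^2$ near $u$. Radii and bounds witnessing this can be chosen in $K$.

For a convex subring $V$ of $M$ we write $\mathfrak m_V$ for its maximal ideal.

**(2.1) Theorem.** *Let $K$ be a submodel and $V$ a convex subring of $M$. Every submodel contained in $K\cap V$ extends to a maximal one, $k$. Each element of $K\cap V$ is congruent modulo $\mathfrak m_V$ to a unique element of $k$.*

*Proof.* $K\cap V$ is $T$-convex by [vdD-L], (4.2). Now apply [vdD-L], (2.12). $\square$

Let $v$ be the valuation of $M$ whose ring is the convex hull of $\mathbb R$. The value group $v(K)$ of a submodel $K$ is a $\Lambda$-vector space.

**(2.2) Theorem.** *For every submodel $k$ we have $\dim v(k\langle t_1,\dots,t_n\rangle)\le\dim v(k)+n$.*

*Proof.* By [vdD2], 5.4; see also [Tr], (4.1). $\square$

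If $K\subseteq V$, a **$V$-shift** of $K$ is an $\mathscr L$-embedding $\sigma:K\to M$ with $\sigma a\equiv a\bmod\mathfrak m_V$ for all $a\in K$.

**(2.3) Lemma.** *Let $k\subseteq K\subseteq V$, let $u$ be a finite basis of $K$ over $k$, and let $x\equiv u\bmod\mathfrak m_V$. Then $u\mapsto x$ extends to a $V$-shift of $K$ over $k$.*

*Proof.* All positive elements of $K$ exceed $\mathfrak m_V$. Hence $x$ lies in every ball around $u$ with radius in $K$, so it has the type of $u$ over $k$. Each function definable over $k$ is Lipschitz on such a ball, with a constant in $K$. $\square$

**(2.4) Definition.** A **gauge** of a submodel $K$ is a positive infinitesimal $\varepsilon\in K$ such that each $a\in K$ satisfies $|a|\le\varepsilon^{-N}$ for some $N\in\mathbb N$. We put
$$V^\varepsilon=\{a\in M\mid |a|\le\varepsilon^{-N}\text{ for some }N\},\qquad V_\varepsilon=\{a\in M\mid |a|\le\varepsilon^{-1/N}\text{ for all }N\ge1\}.$$
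The maximal ideal $\mathfrak m^\varepsilon$ of $V^\varepsilon$ consists of the elements bounded by all powers of $\varepsilon$. The maximal ideal $\mathfrak m_\varepsilon$ of $V_\varepsilon$ consists of those bounded by some root of $\varepsilon$.

By (2.2), every finitely generated submodel $K\ne\mathbb R$ has a gauge $\varepsilon$. If $K\subseteq V$ then $V^\varepsilon\subseteq V$, and if $K\not\subseteq V$ then $V\subseteq V_\varepsilon$.

We need Newton's method in the following form. Norms are Euclidean norms and the associated operator norms.

**(2.5) Lemma.** *Let $G$ be a $C^2$ map from the closed ball of radius $r$ around $x_0\in\mathbb R^n$ to $\mathbb R^n$. Suppose*
$$|D^2G|\le L,\qquad |DG(x_0)^{-1}|\le L,\qquad r\le\frac1{2L^2},\qquad |G(x_0)|<\frac r{2L}.$$
*Then $DG$ is invertible on the ball, and $G$ has exactly one zero there. The distance of this zero from $x_0$ is at most $2L|G(x_0)|$.*

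*Proof.* The map $x\mapsto x-DG(x_0)^{-1}G(x)$ sends the ball into itself and has derivative of norm at most $1/2$. $\square$

By the implicit function theorem, the zero depends continuously on parameters.

Finally, let $K$ be a submodel with finite basis $u=(u_1,\dots,u_n)$. For $a\in K$ we choose a definable function $\hat a$ with $\hat a(u)=a$. Let $\Omega_K$ be the $K$-vector space with basis $du_1,\dots,du_n$, and put $da=D\hat a(u)\,du$. The chain rule gives $df(a)=Df(a)\,da$ whenever $f$ is definable and $C^1$ near the tuple $a$. So $\Omega_K$ does not depend on $u$, and an inclusion $K\subseteq K'$ induces a map $\Omega_K\to\Omega_{K'}$ compatible with $d$.

## 3. Configurations

**(3.1) Lemma.** *Let $\varphi:Q\to\mathbb R^q$ be a restricted solution.*

(i) *There is a $C^\infty$ map $\theta$ from a neighbourhood of the graph of $\varphi$ to $\mathbb R^q$ such that $\Theta:=\partial\theta/\partial w$ is invertible,*
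$$d\theta=\Theta\cdot(dw-P\,dy),$$*and, for $y\in Q$, $\theta(y,w)=0$ if and only if $w=\varphi(y)$.*

(ii) *Let $k$ be a submodel containing $y^*\in Q(M)$ and $\varphi(y^*)$. The Taylor polynomial $\varphi_j$ of degree $j$ at $y^*$ has bounded coefficients in $k$. For some real $C$ we have on $Q(M)$*
$$|\varphi(y)-\varphi_j(y)|\le C|y-y^*|^{j+1},\qquad |D\varphi(y)-D\varphi_j(y)|\le C|y-y^*|^{j}.$$

*Proof.* (i) Let $y_1$ be the centre of $Q$. By Frobenius' theorem and compactness, the solutions with initial value $z$ at $y_1$, for $z$ near $\varphi(y_1)$, exist on a neighbourhood of $Q$ and foliate a neighbourhood of the graph. Let $\theta$ be $z-\varphi(y_1)$ on the leaf with initial value $z$.

(ii) Differentiating the equation shows that each derivative of $\varphi$ is a definable function of $(y,\varphi(y))$. The estimates are Taylor's formula. $\square$

We fix a compact **tube** $\{(y,w)\mid y\in Q,\ |w-\varphi(y)|\le\rho\}$, with $\rho>0$ real, inside the domain of $\theta$. On it, $\theta$, its derivatives and $\Theta^{-1}$ are bounded and Lipschitz. The map $\theta$ is only an auxiliary function and need not be definable in $\mathcal R_\Phi$.

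**(3.2) Definition.** A **configuration** consists of a finitely generated submodel $K$, a map $\varphi\in\Phi$ with box $Q$, and tuples $y,w$ from $K$ such that $y\in Q(M)$ and $w-\varphi(y)$ is infinitesimal. We denote it simply by $K$.

It is **exact** if $w=\varphi(y)$. It is **exact modulo $V$** if $K\subseteq V$ and $w\equiv\varphi(y)\bmod\mathfrak m_V$.

Let $\Delta(K)$ be the quotient of $\Omega_K$ by the span of the components of $dw-P(y,w)\,dy$, and put $\delta(K)=\dim\Delta(K)$. A tuple $t$ from $K$ is a system of **coordinates** if $dt$ is a basis of $\Delta(K)$.

The **join** of two exact configurations $K_1,K_2$ is $K_1\langle K_2\rangle$, with the product of the two maps. It is exact, and its space $\Delta$ is spanned by the images of $\Delta(K_1)$ and $\Delta(K_2)$.

Let $u\in K^n$ be a basis of a configuration $K$, and put
$$\hat\omega=D\hat w-P(\hat y,\hat w)\,D\hat y .$$
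A **chart** is a definable open set $U\subseteq\mathbb R^n$ with $u\in U(M)$, on which $\hat y\in Q$, $(\hat y,\hat w)\in W$, and the finitely many functions under discussion are $C^2$. Every definable property of $u$ holds throughout some chart.

A point $x\in U(M)$ is **exact** if $\hat w(x)=\varphi(\hat y(x))$. In that case $\langle x\rangle$ is an exact configuration, and the chain rule gives:

$(*)$ $\ \Delta(\langle x\rangle)$ is a quotient of $\langle x\rangle^n/(\text{row space of }\hat\omega(x))$, where the row $D\hat a(x)$ is mapped to the differential of $\hat a(x)$.

**(3.3) Lemma.** *Let $a$ be a tuple from $K$, and let $U$ be a chart on which the rows of $\hat\omega$ and $D\hat a$ span a space of constant dimension $m$. Then*
$$Z=\{x\in U(M)\mid x\text{ is exact and }\hat a(x)=a\}$$
*is a closed submanifold of $U(M)$ of codimension $m$, or is empty. Its tangent space at $x$ is the common kernel of these rows.*

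*Proof.* Near each of its points, $Z$ is a fibre of the map $(\theta(\hat y,\hat w),\hat a)$. By (3.1)(i), the Jacobian of this map has the same row space as $\hat\omega$ and $D\hat a$ together. Apply the constant rank theorem. $\square$

**(3.4) Proposition.** *Let $K$ be exact and let $a$ be a tuple from $K$. Let $e$ be the dimension of the span of $da$ in $\Delta(K)$, and let $\psi$ be an $\mathscr L$-formula with $\psi(a,y,w)$. Then there is an exact configuration $(K',\varphi,y',w')$ containing $a$ such that $\psi(a,y',w')$ holds, $da$ spans $\Delta(K')$, and $\delta(K')\le e$.*

*Proof.* Consider the exact configurations with map $\varphi$ that contain $a$, satisfy $\psi$, and in which $da$ spans a space of dimension at most $e$. We may assume that $K$ has least rank $n$ among them. Suppose $da$ does not span $\Delta(K)$.

Take a basis $u$ with bounded entries. Take a bounded chart $U$ on which $\psi(\hat a,\hat y,\hat w)$ holds and the matrices $\hat\omega$ and $(\hat\omega;D\hat a)$ have constant rank. The rank $m$ of the second matrix is less than $n$.

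Put $h(x)=1/\operatorname{dist}(x,\mathbb R^n\setminus U)$. For a linear form $\ell$, let $S_\ell$ be the set of $x\in U$ such that either $h$ is not $C^1$ near $x$, or $Dh(x)+\ell$ lies in the row space of $(\hat\omega;D\hat a)(x)$. For fixed $x$, the second condition confines $\ell$ to an affine space of dimension $m$. Hence $\{(x,\ell)\mid x\in S_\ell\}$ has dimension less than $2n$, and there is a real $\ell$ with $\dim S_\ell<n$.

The set $Z$ of (3.3) contains $u$, and $h+\ell$ attains a minimum on $Z$ at some point $x$. By Lagrange's condition $x\in S_\ell(M)$, so $\operatorname{rk}\langle x\rangle<n$. By $(*)$, $\langle x\rangle$ is among the configurations considered. This contradicts the choice of $n$. $\square$

## 4. Lifting from residue fields

**(4.1) Theorem.** *Let $K$ be a configuration that is exact modulo a convex subring $V$, and let $t$ be coordinates of $K$. Then there is a $V$-shift $\sigma$ of $K$ with $\sigma t=t$ and $\sigma w=\varphi(\sigma y)$.*

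*Proof.* We use induction on $\operatorname{rk}K$, for all $V$ simultaneously. If $K=\mathbb R$, then $w-\varphi(y)$ is real and infinitesimal, hence zero. So let $K\neq\mathbb R$ and let $\varepsilon$ be a gauge of $K$. Then $K$ is also exact modulo $V^\varepsilon$.

**Claim A.** *Some $V^\varepsilon$-shift of $K$ has an exact image.*

Let $k_0$ be a maximal submodel in $K\cap V_\varepsilon$. By (2.1) there are $y_0,w_0$ in $k_0$ congruent to $y,w$ modulo $\mathfrak m_\varepsilon$. Since $Q$ is a closed box and $\varphi$ is Lipschitz, $(k_0,\varphi,y_0,w_0)$ is exact modulo $V_\varepsilon$. Its rank is less than that of $K$, because $\varepsilon\notin k_0$.

By induction, a $V_\varepsilon$-shift maps it to an exact configuration $(k,\varphi,y^*,w^*)$ with $k\subseteq V_\varepsilon$. Replacing $\varepsilon$ by a root, we may assume $|y-y^*|\le\varepsilon^2$.

Let $F\supseteq k$ be a maximal submodel in $K\langle k\rangle\cap V^\varepsilon$. By (2.1) and (2.3), a $V^\varepsilon$-shift maps $K$ into $F$. For the proof of the claim we replace $K,y,w,\varepsilon$ by their images. Now $K\subseteq F$, the element $\varepsilon$ is a gauge of $F$, and
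$$|y-y^*|\le\varepsilon,\qquad w\equiv\varphi(y)\bmod\mathfrak m^\varepsilon .$$

Let $s\in F^n$ be a basis of $F$ over $k$. Until the end of the claim, $\hat y,\hat w,\hat\varepsilon$ are functions definable over $k$ with values $y,w,\varepsilon$ at $s$, and $\hat\omega$ is formed from them.

Let $m$ be the rank of $\hat\omega(s)$. Let $I$ and $J$ be the rows and columns of an $m\times m$ minor of $\hat\omega(s)$ of largest absolute value. By Cramer's rule, each row of $\hat\omega(s)$ is a combination of the rows in $I$ with coefficients in $[-1,1]$.

For $N\geq1$ and a real $e_0>0$, consider the following conditions on a point $x$, where $e:=\hat\varepsilon(x)$.

(a) $0<e<e_0$ and $|\hat w(x)-\varphi_{11N}(\hat y(x))|\le e^{11N}$, where $\varphi_{11N}$ is the Taylor polynomial at $y^*$.

(b) On the ball of radius $e^N$ around $x$, the functions $\hat y,\hat w$ are $C^2$, with first and second derivatives bounded by $e^{-N}$. On this ball $\hat y\in Q$, $|\hat y-y^*|\le2e$ and $(\hat y,\hat w)\in W$.

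(c) On the same ball, $\hat\omega$ has rank $m$, each of its rows is a combination of the rows in $I$ with coefficients in $[-2,2]$, and $|\hat\omega_{IJ}^{-1}|\le e^{-N}$.

Since $\varepsilon$ is a gauge of $F$, we can fix $N$ so that (b) and (c) hold for $x=s$. By (3.1)(ii), (a) also holds for $s$, whatever $e_0$ is. Below, $C$ stands for real constants that do not depend on $x$ or $e_0$, and we take $e_0$ small in comparison with them.

All three conditions are definable over $k$. So they hold on an open cell $X\ni s$, definable over $k$, on which $\hat\varepsilon$ is continuous. The infimum of $\hat\varepsilon$ on $X$ lies in $k$ and is at most $\varepsilon$. Since $k\subseteq V_\varepsilon$, this gives
$$\inf\nolimits_X\hat\varepsilon=0. \tag{1}$$

Let $x\in X$, and let $B_x$ be the ball of radius $e^{7N}$ around $x$. By (a) and (b), $|\hat w-\varphi(\hat y)|\le Ce$ on $B_x$. So $(\hat y,\hat w)$ maps $B_x$ into the tube, within distance $Ce$ of $(y^*,w^*)$. Put
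$$c=\Theta(y^*,w^*)^{-1}\,\theta(\hat y,\hat w).$$
Then $|c(x)|\le Ce^{11N}$, and on $B_x$ we have
$$|c|\le Ce,\qquad |D^2c|\le Ce^{-2N},\qquad Dc=(1+E)\,\hat\omega\ \text{ with }|E|\le Ce .$$
By (c) it follows that $Dc_I=(1+E')\,\hat\omega_I$ for an $m\times m$ matrix $E'$ with $|E'|\le Ce$. Hence $Dc$ and $Dc_I$ both have rank $m$ on $B_x$, and $|(Dc_{IJ})^{-1}|\le2e^{-N}$.

Apply (2.5), with $L=e^{-3N}$ and $r=e^{7N}$, to $c_I$ as a function of the $J$-coordinates. We obtain a unique $\tilde x\in B_x$ that agrees with $x$ outside $J$ and satisfies $c_I(\tilde x)=0$. (For $m=0$ take $\tilde x=x$.) This point is interior to $B_x$ and depends continuously on $x$.

Since $Dc$ and $Dc_I$ have the same row space, $c$ is locally constant on $\{c_I=0\}$ near $\tilde x$. So $x\mapsto c(\tilde x)$ is locally constant on the cell $X$, hence constant. It is bounded by $C\hat\varepsilon(x)$, so by (1) it is zero.

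In particular $c(\tilde s)=0$, that is, $\hat w(\tilde s)=\varphi(\hat y(\tilde s))$. Moreover $|\tilde s-s|\le2\varepsilon^{-3N}|c(s)|\in\mathfrak m^\varepsilon$. By (2.3), $s\mapsto\tilde s$ defines a $V^\varepsilon$-shift of $F$. Its restriction to $K$ proves Claim A.

**Claim B.** *The shift can be chosen to be a $V$-shift that fixes $t$.*

We return to the original $K$. Let $u\in K^n$ be a basis over $\mathbb R$, and put $m=n-\delta(K)$ and $c=\theta(\hat y,\hat w)$.

The matrix $(\hat\omega;D\hat t)(u)$ has an $n\times n$ minor in $K^\times$. We have $Dc=\Theta\hat\omega$, and $\Theta^{-1}$ is bounded. So, by the Cauchy–Binet formula, some $n\times n$ minor of $(Dc;D\hat t)(u)$ is at least a power of $\varepsilon$ in absolute value. As $Dc(u)$ has rank $m$, this minor uses all rows of $D\hat t$ and a set $I$ of $m$ rows of $Dc$.

Also $c(u)\in\mathfrak m_V\subseteq\mathfrak m^\varepsilon$. So for large $N$, Lemma (2.5) applies at $u$ to the map $(c_I,\hat t-\tau)$, with $L=\varepsilon^{-N}$ and $r=\varepsilon^{3N}$, for every $\tau$ with $|\tau-t|\le\varepsilon^{5N}$. We may assume that $\hat\omega$ has rank $m$ on the ball. Let $x(\tau)$ be the zero. As before, $c(x(\tau))$ is locally constant in $\tau$, hence constant.

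Let $x^1$ be the image of $u$ under the shift of Claim A. By uniqueness $x^1=x(\hat t(x^1))$, so the constant is $0$. Hence $x(t)$ is exact. Finally $|x(t)-u|\le2\varepsilon^{-N}|c(u)|\in\mathfrak m_V$. By (2.3), $u\mapsto x(t)$ defines the required shift. $\square$

## 5. The valuation inequality

The next lemma says that the cuts realized in $K$ over $k\langle t\rangle$ are dense modulo $\mathfrak m^\varepsilon$.

**(5.1) Lemma.** *Let $K$ be exact, with gauge $\varepsilon$ and coordinates $t$. Let $k$ be a submodel containing $y^*\in Q(M)$ and $\varphi(y^*)$, where $y\equiv y^*\bmod\mathfrak m_\varepsilon$. Then every $a\in K$ is approximated to within any power of $\varepsilon$ by elements of $k\langle t\rangle$. In particular $v(K)\subseteq v(k\langle t\rangle)$.*

*Proof.* Replacing $\varepsilon$ by a root, we may assume $|y-y^*|\le\varepsilon$. Let $u$ be a basis of $K$, and choose rows $I$ such that $A=(\hat\omega_I;D\hat t)(u)$ is invertible.

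Choose $N\geq1$ with $|A^{-1}|\le\varepsilon^{-N}$ and the following property. On the ball of radius $\varepsilon^N$ around $u$ we have $\hat y\in Q$, and $\hat y,\hat w,\hat t,\hat a$ are $C^2$ with first and second derivatives bounded by $\varepsilon^{-N}$.

For $j\ge11N$ consider
$$G_j=\big((\hat w-\varphi_j(\hat y))_I,\ \hat t-t\big).$$
This map is definable over $k\langle t\rangle$. By (3.1)(ii) there is a real $C$, depending on $j$, with
$$|G_j(u)|\le\varepsilon^j,\qquad |DG_j(u)-A|\le C\varepsilon^{j-N},\qquad |D^2G_j|\le C\varepsilon^{-2N}.$$
By (2.5), with $L=\varepsilon^{-3N}$ and $r=\varepsilon^{7N}$, the map $G_j$ has a nonsingular zero $x$ with $|x-u|\le2\varepsilon^{j-3N}$. This zero is isolated, so it lies in $k\langle t\rangle$. Moreover $|\hat a(x)-a|\le2\varepsilon^{j-4N}$.

The last assertion follows because each nonzero element of $K$ exceeds a power of $\varepsilon$ in absolute value. $\square$

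**(5.2) Proposition.** *Let $K\ne\mathbb R$ be exact, with gauge $\varepsilon$. There is an exact configuration $K'$ such that*

(i) $\delta(K')<\delta(K)$;

(ii) *every element of $K\cap V_\varepsilon$ is congruent modulo $\mathfrak m_\varepsilon$ to an element of $K'$;*

(iii) $\dim v(K)-\delta(K)\le\dim v(K')-\delta(K')$.

*Proof.* Form $k_0\subseteq K\cap V_\varepsilon$ as at the beginning of Claim A in (4.1). It is exact modulo $V_\varepsilon$. Let $t^0$ be coordinates of $k_0$. By (4.1), a $V_\varepsilon$-shift fixing $t^0$ maps $k_0$ to an exact configuration $(k,\varphi,y^*,w^*)$. Then $t^0$ lies in both $K$ and $k$, and it is a system of coordinates of $k$.

Let $t'$ be a maximal subtuple of $t^0$ whose differentials are independent in $\Delta(K)$. Extend it to coordinates $(t',t'')$ of $K$. By (5.1) we have $v(K)\subseteq v(k\langle t''\rangle)$, so (2.2) gives
$$\dim v(K)\le\dim v(k)+|t''|. \tag{2}$$
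The tuple $t''$ is nonempty, since $v(\varepsilon)\notin v(k)$.

In the space $\Delta$ of the join of $K$ and $k$, the differentials of all elements of $k$ lie in the span of $dt^0$, hence in the span of $dt'$. Apply (3.4) to this join and a basis of $k$. We get an exact $K'\supseteq k$ with
$$\delta(K')\le|t'|=\delta(K)-|t''|.$$
This gives (i), and with (2) it gives (iii). Assertion (ii) holds already for $k$. $\square$

**(5.3) Corollary.** *Every exact configuration $K$ satisfies $\dim v(K)\le\delta(K)$.*

*Proof.* This is clear for $K=\mathbb R$. The general case follows from (5.2) by induction on $\delta(K)$. $\square$

## 6. The sets definable in $\mathcal R_\Phi$

**(6.1) Definition.** A set $X\subseteq\mathbb R^l$ is **existential** if
$$X=\{\alpha\mid\exists y\in Q\ \ \psi(\alpha,y,\varphi(y))\}$$
for some $\varphi\in\Phi$ with box $Q$ and some $\mathscr L$-formula $\psi$.

For a tuple $a$ from $M$, let $\mu(a)$ be the least value of $\delta(K)$ over all exact configurations $K$ containing $a$. Let $\operatorname{cl}(a)$ be the union of all exact configurations $K$ that contain $a$ and in which $da$ spans $\Delta(K)$.

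Since $\Phi$ is closed under products, the existential sets are closed under finite unions, intersections, products and projections. They include the definable sets of $\mathcal R$ and the graphs of the maps in $\Phi$. Taking joins shows that the union defining $\operatorname{cl}(a)$ is directed.

**(6.2) Lemma.** *Let $a\in M^l$.*

(i) *If $K$ is exact, contains $a$, and $\delta(K)\le\mu(a)$, then $da$ spans $\Delta(K)$. Hence $K\subseteq\operatorname{cl}(a)$.*

(ii) *If $b\in\operatorname{cl}(a)$, then $(a,b)\in Y(M)$ for some existential $Y\subseteq\mathbb R^{l+1}$ whose fibres $Y_\alpha$ have uniformly bounded finite size.*

*Proof.* (i) By (3.4), the span of $da$ has dimension at least $\mu(a)$.

(ii) By (5.3), for every $\alpha\in M^l$ the field $\operatorname{cl}(\alpha)$ has a value group of dimension at most $l$ over $\Lambda$. Its residue field is $\mathbb R$. By Krull's bound on the size of a valued field, $|\operatorname{cl}(\alpha)|\le2^{2^{\aleph_0}}<\kappa$.

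Take an exact $K$ containing $a$ and $b$ in which $da$ spans $\Delta(K)$. Take a chart $U\subseteq\mathbb R^n$ on which $(\hat\omega;D\hat a)$ has rank $n$, and put
$$Y=\{(\hat a(x),\hat b(x))\mid x\in U\text{ exact}\}.$$
By $(*)$, each fibre $Y(M)_\alpha$ is contained in $\operatorname{cl}(\alpha)$. By saturation these fibres are finite and uniformly bounded. $\square$

**(6.3) Proposition.** *Let $X\subseteq\mathbb R^{l+1}$ be existential and let $a\in M^l$. Every boundary point $b$ of the fibre $X(M)_a$ lies in $\operatorname{cl}(a)$.*

*Proof.* Let $M_0$ be an elementary substructure of $M$ for the full language, of size less than $\kappa$, containing $a$ and $b$. Let $V$ be its convex hull.

**Claim.** *Let $K'\subseteq V$ be exact, and let $a',b'$ in $K'$ be congruent to $a,b$ modulo $\mathfrak m_V$. Then every chart $U$ of $K'$ contains an exact point $x$ with $\hat a'(x)=a$ and $\hat b'(x)=b$.*

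Let $u$ be the basis of $K'$. The nonzero elements of $K'$ are units of $V$. So there is a positive $\eta\in M_0$ such that $|u|\le1/\eta$ and the open ball of radius $\eta$ around $u$ lies in $U(M)$. The exact points with these two properties form a closed bounded set, given by a formula with parameters in $M_0$. On this set, the distance from $(\hat a'(x),\hat b'(x))$ to $(a,b)$ attains a minimum. The minimum lies in $M_0\cap\mathfrak m_V=\{0\}$. This proves the claim.

Let $X$ be given by $\psi$ and $\varphi$. By saturation there is $b_1\in X(M)_a$ with $b_1\equiv b\bmod\mathfrak m_V$. By (3.4) there is an exact $K$ containing $a,b_1$ and witnesses $y,w$ for $\psi(a,b_1,y,w)$, such that $da$ and $db_1$ span $\Delta(K)$.

Join $K$ with a configuration attaining $\mu(a)$. By (6.2)(i), $da$ and $db_1$ still span $\Delta(K)$, and now $\delta(K)\le\mu(a)+1$.

**Case 1.** $K\not\subseteq V$. Then $V\subseteq V_\varepsilon$ for a gauge $\varepsilon$ of $K$. Apply (5.2), and repeat as long as the resulting configuration is not contained in $V$. Each step lowers $\delta$. We arrive at an exact $K'\subseteq V$ with $\delta(K')\le\mu(a)$ that contains elements congruent to $a,b$ modulo $\mathfrak m_V$.

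Apply the claim to a chart of $K'$ on which $\hat\omega$ has constant rank. By $(*)$, the resulting configuration $\langle x\rangle$ contains $a,b$ and satisfies $\delta(\langle x\rangle)\le\delta(K')\le\mu(a)$. By (6.2)(i), $b\in\operatorname{cl}(a)$.

**Case 2.** $K\subseteq V$. Take a chart $U\subseteq\mathbb R^n$ on which $\psi(\hat a,\hat b_1,\hat y,\hat w)$ holds, $(\hat\omega;D\hat a;D\hat b_1)$ has rank $n$, and $(\hat\omega;D\hat a)$ has constant rank $m$. The claim gives an exact $x\in U(M)$ with $\hat a(x)=a$ and $\hat b_1(x)=b$.

If $m=n$, then $b\in\operatorname{cl}(a)$ by $(*)$. Otherwise $m=n-1$. Then the set $Z$ of (3.3) is a curve through $x$ on which $\hat b_1$ has nonzero derivative. Since $\hat b_1(Z)\subseteq X(M)_a$, the point $b$ is interior to $X(M)_a$. This contradicts the assumption on $b$. $\square$

We can now prove the main result.

**(6.4) Theorem.** *Let $\mathcal R$ be a polynomially bounded o-minimal expansion of the real field with field of exponents $\Lambda$. Let $\Phi$ be a set of restricted solutions, closed under finite products. Then:*

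(i) *Every set definable in $\mathcal R_\Phi$ is existential.*

(ii) *$\mathcal R_\Phi$ is o-minimal and polynomially bounded, with field of exponents $\Lambda$.*

(iii) *For each $f:\mathbb R\to\mathbb R$ definable in $\mathcal R_\Phi$ and each $N$, there is $g$ definable in $\mathcal R$ with $|f(x)-g(x)|\le x^{-N}$ for all large $x$.*

*Proof.* Let $X\subseteq\mathbb R^{l+1}$ be existential. By (6.3), (6.2)(ii) and saturation, there is an existential $Y\subseteq\mathbb R^{l+1}$ with uniformly bounded finite fibres such that $Y_\alpha$ contains the boundary of $X_\alpha$ for every $\alpha$.

We show by induction on the ambient dimension that complements of existential sets are existential. This is trivial in dimension $0$. Assume it for subsets of $\mathbb R^l$, and let $X,Y$ be as above.

The sets $\{\alpha\mid |Y_\alpha|\ge j\}$ are existential. By induction, so are the sets $A_j=\{\alpha\mid |Y_\alpha|=j\}$. For $\alpha\in A_j$, the points of $Y_\alpha$ and the open intervals they determine divide $\mathbb R$ into $2j+1$ pieces. Each piece is contained in $X_\alpha$ or disjoint from it. The set
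$$C_{ij}=\{(\alpha,\beta)\mid\alpha\in A_j\text{ and }\beta\text{ lies in the }i\text{-th piece}\}$$
is existential. So is the projection $B_{ij}$ of $C_{ij}\cap X$ to $\mathbb R^l$, and by induction so is $\mathbb R^l\setminus B_{ij}$. The complement of $X$ is the finite union of the sets
$$C_{ij}\cap\big((\mathbb R^l\setminus B_{ij})\times\mathbb R\big).$$
This proves (i). The case $l=0$ shows that definable subsets of $\mathbb R$ have finite boundary, so $\mathcal R_\Phi$ is o-minimal.

Now let $f$ be definable in $\mathcal R_\Phi$ and let $\xi\in M$ be positive and infinite. By (i) and (6.3), applied to the graph of $f$, we have $f(\xi)\in\operatorname{cl}(\xi)$. So some exact $K$ contains $\xi$ and $f(\xi)$, and $d\xi$ spans $\Delta(K)$. By (5.3),
$$1\le\dim v(K)\le\delta(K)\le1 .$$
Hence $v(K)=\Lambda\,v(\xi)$. So either $f(\xi)=0$, or $|f(\xi)|/\xi^\lambda$ lies between two positive reals for some $\lambda\in\Lambda$. By o-minimality the same holds for all large real arguments. This proves (ii).

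It also follows that $\xi$ is a coordinate of $K$ and that $1/\xi$ is a gauge. Apply (5.1) with $k=\mathbb R$ and with $y^*$ the standard part of $y$. We get a definable $g$ with $|f(\xi)-g(\xi)|\le\xi^{-N}$. By o-minimality this gives (iii). $\square$

The question of the introduction is a special case.

**(6.5) Corollary.** *The structures $(\mathcal R,\exp|_{[0,1]})$ and $(\mathcal R,\exp|_{[0,1]},\sin|_{[0,1]})$ are polynomially bounded, with field of exponents $\Lambda$.*

*Proof.* Apply (6.4) to the equation $w'=w$ and the system $w_1'=w_2$, $w_2'=-w_1$. $\square$

**(6.6) Corollary.** *$\mathcal R$ has a polynomially bounded o-minimal expansion, with field of exponents $\Lambda$, that defines all of its own restricted solutions.*

*Proof.* Adjoin all restricted solutions, repeat this $\omega$ times, and take the union. Each definable set of the union is definable at a finite stage. $\square$

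The two theorems mentioned at the beginning no longer need their extra hypothesis. Put $\mathcal R_1=(\mathcal R,\exp|_{[-1,1]})$. By (6.4) it is polynomially bounded with field of exponents $\Lambda$.

**(6.7) Corollary.** *The theory of $(\mathcal R,\exp)$ is model complete in the language $\mathscr L\cup\{\exp\}$.*

*Proof.* Since $\mathcal R_1$ is polynomially bounded and defines the restricted exponential, [vdD-S], Theorem B applies. It gives quantifier elimination for $(\mathcal R_1,\exp)$ in the language with $\exp$, $\log$ and a symbol for each function definable in $\mathcal R_1$. By (6.4)(i), the graph of each such function is existentially definable in $\mathscr L\cup\{\exp\}$. $\square$

**(6.8) Corollary.** *For every $S\subseteq\mathbb R$, the expansion of $\mathcal R$ by the power functions $x^s$ $(s\in S)$ is polynomially bounded, with field of exponents $\Lambda(S)$.*

*Proof.* Miller proves this under the assumption that each $x^s|_{[1,2]}$ is definable ([Mi2], section 4). The structure $\mathcal R_1$ satisfies that assumption. The expansion of $\mathcal R$ is a reduct of the corresponding expansion of $\mathcal R_1$, and its field of exponents contains $\Lambda$ and $S$. $\square$

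## 7. Counter examples

The first two examples show limits of (6.4). The third shows why its proof needs (4.1).

**(7.1) Example.** The equation must be regular along the whole graph, even if the solution is smooth. Let $\mathcal R$ be the real field. On $(0,1]$, each of
$$x^{\sqrt2},\qquad e^{-1/x},\qquad \big(e^{-1/x}\cos(1/x),\ e^{-1/x}\sin(1/x)\big)$$
solves a linear system with rational function coefficients whose only pole is at $0$. The last two extend to $C^\infty$ maps on $[0,1]$. Adding the first enlarges the field of exponents. Adding the second destroys polynomial boundedness, and adding the third destroys o-minimality.

**(7.2) Example.** The differential equation cannot be replaced by analyticity. Le Gal [LG] constructs a polynomially bounded o-minimal structure whose expansion by the restricted analytic functions is not o-minimal.

**(7.3) Example.** Adjoining one value of a restricted solution to a submodel can enlarge the value group. So (6.4) cannot be proved by adjoining such values one at a time as immediate extensions.

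Let $\mathcal R$ be the real field, let $\varepsilon$ be a positive infinitesimal, and take $0<\eta\in\mathfrak m^\varepsilon$. Put $k=\langle\varepsilon,e^\varepsilon+\eta\rangle$. For a nonzero real polynomial $p$, the analytic germ $p(x,e^x)$ at $0$ is nonzero. Hence
$$v\big(p(\varepsilon,e^\varepsilon+\eta)\big)=v\big(p(\varepsilon,e^\varepsilon)\big)\in\mathbb N\,v(\varepsilon),$$
and so $v(k)=\mathbb Q\,v(\varepsilon)$. But $k\langle e^\varepsilon\rangle$ contains $\eta$. Here $(k,\exp,\varepsilon,e^\varepsilon+\eta)$ is exact modulo $V^\varepsilon$, and Theorem (4.1) replaces it by the exact configuration $\langle\varepsilon,e^\varepsilon\rangle$.
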